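# Norm varieties detect symbols: binary motives and the cohomology of large quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a class in $H^n(F,\mathbb Z/2)$ which has a norm variety is a symbol. This gives Vishik's conjecture on binary motives and the Izhboldin–Vishik conjecture on maximal splitting. On the way we prove the Kahn–Rost–Sujatha conjecture on unramified cohomology of quadrics and Karpenko's conjecture on torsion in their Chow groups.

## 1. Introduction

All fields have characteristic $\ne2$ and all quadratic forms are nondegenerate. Write $H^n(F)=H^n(F,\mathbb Z/2)$ and $H^n(E/F)=\ker(H^n(F)\to H^n(E))$. A *symbol* is a product of classes of degree one.

A *$\nu_m$-variety* is a smooth projective variety of dimension $2^m-1$ whose Chern numbers are all even and whose additive Chern number $s_{2^m-1}$ is not divisible by $4$. Call a smooth projective variety *$m$-pointed* if it receives a morphism from a $\nu_i$-variety for each $0\le i\le m$. A *$\nu_{\le m}$-variety* is an $m$-pointed $\nu_m$-variety.

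A quadric of dimension $2^i-1$ is a $\nu_i$-variety, so the quadric of a form of dimension $>2^m$ is $m$-pointed. In characteristic $0$ every $\nu_m$-variety is a $\nu_{\le m}$-variety (Vishik; see [Se, §2]).

The $\nu_m$-condition makes the Euler characteristic in Morava K-theory $K(m)$ invertible. Petrov and Semenov [PS] use this to compute the Morava motive attached to a symbol. Their work and its sequels [SS, LS] seek to recover Chow groups and cohomological invariants from such data. Every symbol of degree $n$ is split by a $\nu_{\le n-1}$-variety. Our main result is the converse.

**Theorem A.** *Let $n\ge2$ and let $X$ be a connected $\nu_{\le n-1}$-variety over $F$. Then every element of $H^n(F(X)/F)$ is a symbol.*

This is the case $p=2$ of the general conjecture on norm varieties recorded in [Se, §4].

**Corollary B.**

1. *Let $q$ be anisotropic with $2^{n-1}<\dim q\le2^n$, $n\ge2$. The following are equivalent: (i) $q$ is a Pfister neighbor; (ii) $H^n(F(q)/F)\neq0$; (iii) the upper motive of the quadric of $q$ is binary.*
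2. *These conditions hold if the higher Witt indices satisfy $i_1(q)>i_t(q)$ for all $t>1$. In particular they hold if $\dim q>2^{n-1}+2^{n-3}$ and $i_1(q)=\dim q-2^{n-1}$.*
3. *In characteristic $0$, every indecomposable binary summand of positive dimension in the motive of a quadric is a Tate twist of the Rost motive of a symbol.*
4. *In characteristic $0$, Semenov's degree $5$ invariant [Se] of a group of type $E_8$ with trivial Rost invariant is a symbol.*

Part 3 is Vishik's conjecture [Vi, Conj. 4.21], and part 2 was conjectured by Izhboldin and Vishik [IV]. The implication (ii)⇒(i) was known for $n\le4$ [KRS] and for $\dim q\ge2^n-7$ [IV]. The papers [IV, Se] attach cohomology classes to binary motives, but do not show that they are symbols.

The proof of Theorem A uses the next result.

**Theorem C.** *If $n\geq 1$ and $\dim q>2^n$, then $H^n(F)\to H^n_{\rm nr}(F(q)/F)$ is bijective.*

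This is the Kahn–Rost–Sujatha conjecture ([KRS, p. 845], [LS, Conj. 7.6]). Injectivity is due to Orlov, Vishik and Voevodsky [OVV, Thm. 4.2]. Surjectivity was known for $n\le4$ [KRS]. Pfister forms show that the bound is sharp.

**Theorem D.** *If $\dim q>2^{p+1}$, then the quadric $Q$ of $q$ has $\mathrm{CH}^p(Q)=\mathbb Z h^p$, where $h$ is the hyperplane class.*

Karpenko [K1, Conj. 0.1] conjectured that $\mathrm{CH}^p(Q)$ is torsion-free when $\dim Q$ is large in terms of $p$. This was known for $p\le4$, and Morava K-theory gave torsion-freeness for $q\in I^{m+2}$ and $p<2^m$; see [SS]. We do not claim that the bound in Theorem D is optimal.

Theorems C and D follow from a vanishing theorem for Čech simplicial schemes (Theorem 4.2). For Theorem A we lift the class to a quadratic form. We then correct the lift by successively higher powers of the fundamental ideal until it is similar to a Pfister form. Theorem C shows that the corrections are defined over $F$.

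## 2. Standard facts

### Quadratic forms

We use the Milnor conjectures $e_n:I^n/I^{n+1}\cong H^n$ [V2, OVV]. We also use the theorems of Springer, Cassels–Pfister and Arason–Pfister [EKM], and the following.

**(Q1)** If $\pi$ is an $n$-fold Pfister form, then $H^n(F(\pi)/F)=\{0,e_n(\pi)\}$ [OVV, Thm. 2.1].

**(Q2)** An anisotropic form of dimension $\le2^m$ stays anisotropic over $F(q)$ if $\dim q>2^m$. If $q$ is anisotropic and $2^m<\dim q\le 2^{m+1}$, then $i_1(q)\le\dim q-2^m$ [Ho].

Motives have $\mathbb F_2$-coefficients, and $\mathbf 1\{b\}=\mathbb Z/2(b)[2b]$. A motive is *binary of dimension $b$* if it becomes $\mathbf 1\{a\}\oplus\mathbf 1\{a+b\}$ over $\bar F$. The *upper motive* of a projective homogeneous variety is the indecomposable summand which contains $\mathbf 1$ over $\bar F$.

**(Q3)** Let $U$ be the upper motive of the quadric of an anisotropic form $q$. Its highest Tate summand over $\bar F$ is $\mathbf 1\{b\}$, where $b=\dim q-i_1(q)-1$, and the inclusion $\mathbf 1\{b\}\to U$ is defined over $F$. If $U$ is binary, then $b+1$ is a power of $2$ and $U$ splits whenever $q$ becomes isotropic. If $i_1(q)>i_t(q)$ for all $t>1$, then $U$ is binary. See [IV], [Vi, §§4, 7] and [EKM].

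### Characteristic numbers

For $X$ smooth projective of dimension $b>0$, put $\eta(X)=\frac12\deg c_b(-T_X)\in\mathbb Z$.

**(N1)** Let $f:X'\to X$ be a morphism of connected smooth projective varieties of dimension $b$. If all closed points of $X$ have even degree, then $\eta(X')\equiv\deg f\cdot\eta(X)\pmod 2$. This is Rost's degree formula [M2].

**(N2)** Let $m\geq1$. A variety of dimension $2^m-1$ with even Chern numbers is a $\nu_m$-variety if and only if $\eta$ is odd. Indeed, the ideal of classes with even Chern numbers in the Lazard ring is generated by the quadrics of dimensions $2^i-1$ (see [M1]). Both $\eta$ and $s_{2^m-1}/2$ are odd on the quadric with $i=m$, and even on multiples of those with $i<m$.

### Motivic cohomology

Purely inseparable extensions do not change Witt rings, Galois cohomology or mod $2$ motivic cohomology. So we pass to the perfect closure whenever we use motivic cohomology or alterations.

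Write $H^{a,w}$ for mod $2$ motivic cohomology of degree $a$ and weight $w$. Let $\tau\in H^{0,1}(F)$ be the generator, $\rho=(-1)\in H^{1,1}(F)$, and $\mathfrak m=(\tau,\rho)$.

By [V2], $\mathbb Z/2(w)$ is the truncation in degrees $\le w$ of $A=R\varepsilon_*\mathbb Z/2$, where $\varepsilon$ maps the étale site to the Nisnevich site. Let $\mathcal H^n$ be the cohomology sheaves of $A$.

For a nonempty smooth $X$, let $\mathcal X$ be its Čech simplicial scheme and let $\tilde{\mathcal X}$ be the cofiber of $\mathcal X_+\to S^0$. Since $\mathcal X$ is étale locally contractible, $H^{a,w}(\mathcal X)=H^{a,w}(F)$ for $a\le w$. Put
$$M=H^{*,*}(\mathcal X)/H^{*,*}(F)\cong\tilde H^{*+1,*}(\tilde{\mathcal X}).$$
Thus $M^{a,w}=H^{a,w}(\mathcal X)$ for $a>w$, and $M^{a,w}=0$ for $a\le w$ or $w<0$. The triangle $\mathbb Z/2(n-1)\xrightarrow{\tau}\mathbb Z/2(n)\to\mathcal H^n[-n]$ gives an exact sequence
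$$0\to M^{n,n-1}\to H^n(F)\to H^0(\mathcal X,\mathcal H^n)\to M^{n+1,n-1}.\tag{2.1}$$
The third group consists of the unramified classes on $X$ whose two pullbacks to $X\times X$ agree. For connected $X$ we get $M^{n,n-1}=H^n(F(X)/F)$.

**(G)** Let $D$ be an effective geometric motive or the motive of $\tilde{\mathcal X}$, and let $Y$ be smooth. If $H^{*,w}(D_E)=0$ for the function fields $E$ of the components of $Y$, then $H^{*,w}(D\otimes Y)=0$.

Indeed, $U\mapsto H^{a,w}(D\otimes U)$ is a homotopy invariant presheaf with transfers. Its Zariski sheaf injects into its generic stalks [MVW, Lecture 11], and Zariski descent gives the claim.

## 3. Instability with respect to weight

We use the motivic Steenrod operations of [V1], with $P^i=Sq^{2i}$ and $Sq^{2i+1}=Sq^1P^i$. Recall that $P^i$ vanishes on $\tilde H^{a,w}$ if $i>a-w$ and $i\ge w$ [V1, Lemma 9.9]. By the Cartan formula and $Sq^1\tau=\rho$, the operations preserve $\mathfrak m\tilde H^{*,*}$.

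The following lemma gives a form of instability with no condition on $a$. It rests on a comparison of motivic and simplicial operations, of the kind studied in [BJ, GW].

**Lemma 3.1.** *Let $Z$ be a pointed motivic space and $y\in\tilde H^{a,w}(Z)$.*

*(a) If $i>w$, then $Sq^{2i}y$ and $Sq^{2i+1}y$ lie in $\mathfrak m\tilde H^{*,*}(Z)$.*

*(b) If $a=2w+1$, then $Sq^ay=y^2$.*

*Proof.* For $a\le2w$, part (a) follows from the vanishing just recalled. So assume $a>2w\geq 0$. It suffices to treat the fundamental class $\iota$ of $K=K(\mathbb Z/2(w),a)$. A bar denotes the image in étale cohomology, so $\bar\tau=1$.

*Step 1.* Since $a\geq 2w$, the motive of $K$ is a direct sum of Tate motives $\mathbb Z/2(j)[l]$ ([V3]; [HKØ, §3] in positive characteristic). Hence each $H^{c,d}(K)$ injects into $H^c_{\text{ét}}(K)$.

Let $K_0=K(\mathbb Z/2,a)$ be the ordinary Eilenberg–Mac Lane simplicial set, with fundamental class $z_0$ of weight $0$. The map $K_0\to K$ classifying $\tau^wz_0$ is an étale local equivalence. So it induces an isomorphism on étale cohomology.

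*Step 2.* For $0\le j\le a$, the étale Steenrod square $Sq^j_{\text{ét}}\bar\iota$ lifts to a class $\sigma_j\in\tilde H^{a+j,2w}(K)$.

Indeed, $A$ is a sheaf of $E_\infty$-algebras. The homotopy orbit complex $(\mathbb Z/2(w)^{\otimes2})_{h\Sigma_2}$ has cohomology sheaves in degrees $\le2w$. Its multiplication map to $A$ therefore factors through the truncation $\mathbb Z/2(2w)$. Take for $\sigma_j$ the image of the class $e_{a-j}\otimes\iota\otimes\iota$ that defines the Steenrod square, where $e_{a-j}$ generates $H_{a-j}(\Sigma_2)$.

*Step 3.* Let $u$ be a variable and put $v=u^2+\rho u$. For a motivic class $y$ on a space $Z$, define
$$S(y)=\sum_{i\ge0}\Big(\overline{Sq^{2i}y}+\overline{Sq^{2i+1}y}\cdot\frac uv\Big)v^{-i}\in H^*_{\text{ét}}(Z)[[u^{-1}]].$$
Since $(u/v)^2=v^{-1}(1+\rho u/v)$, the Cartan formulas [V1, §9] say that $S$ is multiplicative.

Let $x\in H^{1,0}$ be the generator for the simplicial set $B\mathbb Z/2$. The operations $Sq^j$ with $j\ge2$ vanish on $\tau$ and on $\tau x$. Hence
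$$S(\tau)=\frac u{u+\rho}=\frac{u^2}v,\qquad S(\tau x)=x+\frac{\rho x+x^2}{u+\rho},\qquad S(x)=x+\frac{x^2}u.$$
So $S(z)=\sum_jSq^j_{\rm top}(z)u^{-j}$ when $z$ is a product of degree one classes on a simplicial set. The coefficients on both sides are stable operations, and stable operations are detected on such products. The formula therefore holds for $z_0$. By Step 1,
$$S(\iota)=v^{-w}\sum_{j=0}^a\bar\sigma_j\,u^{2w-j}.\tag{3.1}$$

*Step 4.* Expand (3.1) in the basis $1,u$ over Laurent series in $v^{-1}$. The terms with $j\le2w$ involve only powers $v^{-i}$ with $i\le w$. For $k\ge1$ we have $u^{-k}=(u+\rho)^kv^{-k}$, and
$$(u+\rho)^k=\sum_ec_{k,e}\,v^e\rho^{k-2e}+u\cdot(\text{a polynomial in }v,\rho),\qquad c_{k,e}\in\mathbb F_2 .$$
For $i>w$, comparing coefficients of $v^{-i}$ gives
$$Sq^{2i}\iota=\sum_{k-e=i-w}c_{k,e}\,\tau^e\rho^{k-2e}\sigma_{2w+k},$$
where $\sigma_j=0$ for $j>a$. Here both sides have bidegree $(a+2i,w+i)$ and the same étale image, so they agree by Step 1. Each monomial $\tau^e\rho^{k-2e}$ has weight $i-w>0$. This proves (a).

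If $a=2w+1$, the coefficient of $uv^{-w-1}$ in (3.1) is $\bar\sigma_a=\bar\iota^{\,2}$. This proves (b). ∎

The Milnor operations $Q_i$ have bidegree $(2^{i+1}-1,2^i-1)$. They commute and square to zero, and $Q_0=Sq^1$.

Modulo $\mathfrak m$, the dual Steenrod algebra is $\Lambda(\tau_0,\tau_1,\dots)\otimes\mathbb F_2[\xi_1,\xi_2,\dots]$ with Milnor's coproduct. The operations $Q_k$ and $P^r$ are dual to $\tau_k$ and $\xi_1^r$ [V1, §§12–13]. Thus Milnor's relation $Q_kP^r\equiv P^rQ_k+Q_{k+1}P^{r-2^k}$ holds modulo $\mathfrak m$. Iterating it gives, for $b=2^m-1$,
$$Sq^{2b+1}\equiv Q_m+\sum_{k<m}P^{\,b-2^k+1}Q_k\pmod{\mathfrak m}.\tag{3.2}$$

## 4. The vanishing theorem

Let $X$ be $m$-pointed, $m\ge1$. By Voevodsky's theorem [V2, Thm. 3.2], $\ker Q_i=\operatorname{im}Q_i$ on $M$ for $0\le i\le m$. We need the contracting homotopies from his proof, and recall their construction.

Let $Y\to X$ be a morphism from a $\nu_i$-variety, with $i\ge1$ and $d=2^i-1$. There are a vector bundle $V$ on $Y$, of some rank $r$, and a map $T^{r+d}\to\mathrm{Th}(V)$ inducing the degree map on zero-cycles. Let $C$ be its cofiber. The Thom class lifts to $t\in\tilde H^{2r,r}(C)$. Let $\theta$ be the pullback to $C$ of the generator of $\Sigma T^{r+d}$. Voevodsky shows that $Q_it=\theta$ and $Q_jt=0$ for $j<i$.

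For every pointed space $Z$ there is an exact sequence
$$\tilde H^{a-1,w}(Y_+\wedge Z)\to\tilde H^{a-2d-1,w-d}(Z)\xrightarrow{\theta\wedge}\tilde H^{a+2r,w+r}(C\wedge Z)\to\tilde H^{a,w}(Y_+\wedge Z).\tag{4.1}$$
Its last map sends $t\wedge z$ to the pullback of $z$.

For $Z=\tilde{\mathcal X}$ the outer terms vanish. So the equation $t\wedge z=\theta\wedge\kappa_i(z)$ defines an $H^{*,*}(F)$-linear operator $\kappa_i$ on $M$, of bidegree opposite to that of $Q_i$. The Cartan formula gives
$$Q_i\kappa_i+\kappa_iQ_i=\mathrm{id},\qquad Q_j\kappa_i=\kappa_iQ_j\quad(j<i).\tag{4.2}$$

**Lemma 4.1.** *Suppose that $M$ vanishes in weights $<w$, and let $x\in M$ have weight $w$. Put $x_i=Q_{i-1}\cdots Q_0x$ and $b=2^m-1$. Then*
$$Q_0x=\kappa_1\cdots\kappa_m\,Sq^{2b+1}x_m .$$

*Proof.* The class $x_i$ has weight $w+2^i-1-i$. So for $1\le i\le m$ the class $\kappa_ix_i$ has weight $w-i$ and is zero. By (4.2), $x_i=\kappa_ix_{i+1}$. Hence $x_1=\kappa_1\cdots\kappa_mQ_mx_m$.

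The class $x_m$ is killed by $Q_0,\dots,Q_{m-1}$, so (3.2) gives $Q_mx_m\equiv Sq^{2b+1}x_m\pmod{\mathfrak mM}$. The $\kappa_i$ preserve $\mathfrak mM$, and $\mathfrak mM$ is zero in weight $w$. ∎

**Theorem 4.2.** *If $X$ is $m$-pointed, then $H^{a,w}(F)\to H^{a,w}(\mathcal X)$ is bijective for all $w<m$ and all $a$.*

*Proof.* Otherwise choose $0\neq x\in M$ of least weight $w<m$, and of least degree in that weight. Acyclicity of $Q_0$ gives $Q_0x\ne0$.

The class $x_m$ has weight $b+w-m<b$. By Lemma 3.1(a), $Sq^{2b+1}x_m\in\mathfrak mM$. By Lemma 4.1, $Q_0x$ lies in the weight $w$ part of $\mathfrak mM$, which is zero. This is a contradiction. ∎

## 5. Proofs of Theorems C and D

*Proof of Theorem C.* The quadric $Q$ is $n$-pointed. By (2.1) and Theorem 4.2, $H^n(F)\cong H^0(\mathcal X,\mathcal H^n)$.

The generic fiber of $p_1:Q\times Q\to Q$ is rational, so $p_1^*$ is bijective on unramified cohomology. Its inverse is restriction to the diagonal. That restriction is also a left inverse of $p_2^*$, so $p_1^*=p_2^*$. Hence $H^0(\mathcal X,\mathcal H^n)=H^n_{\rm nr}(F(q)/F)$. ∎

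**Corollary 5.1.** *Let $\dim q>2^n$. If the two pullbacks of $\beta\in H^n(F(Q))$ to $F(Q\times Q)$ agree, then $\beta$ comes from a unique element of $H^n(F)$.*

*Proof.* Let $Z\subset Q$ be a prime divisor. The residue of $p_2^*\beta$ along $Z\times Q$ is zero, and that of $p_1^*\beta$ is the image of $\partial_Z\beta$. The extension $F(Z\times Q)/F(Z)$ is purely transcendental, so $\partial_Z\beta=0$. Apply Theorem C. ∎

Theorem D follows from a Lefschetz theorem.

**Theorem 5.2.** *Let $Q\subset\mathbb P$ be the quadric of a form $q$ of dimension $>2^{w+1}$. Then $H^{a,w}(\mathbb P)\to H^{a,w}(Q)$ is bijective for all $a$.*

*Proof.* Let $D_q$ be the cone of the map of motives $Q\to\mathbb P$. We prove $H^{*,w}(D_q)=0$ over all fields, by induction on $w\geq0$.

First suppose $q=\mathbb H\perp q'$. Let $x\in Q$ be a rational point, with tangent hyperplane $T$. Removing $x$ from $\mathbb P$ and $Q$ does not affect weight $w$, because $\dim Q>w$. The hyperplane $T$ meets $Q\setminus x$ transversally, and $\mathbb P\setminus T$ and $Q\setminus T$ are affine spaces. The pair $(T\setminus x,(Q\cap T)\setminus x)$ is an affine line bundle over the pair $(\mathbb P',Q')$ attached to $q'$. The Gysin sequences therefore give
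$$H^{a,w}(D_q)\cong H^{a-2,w-1}(D_{q'}).$$
The right side is zero if $w=0$. If $w\ge1$, it is zero by induction, since $\dim q'>2^w$.

Now let $q$ be arbitrary and take $X=Q$. By the isotropic case and (G), $H^{*,w}(D_q\otimes Q^r)=0$ for all $r\ge1$. Hence $H^{*,w}(D_q\otimes\mathcal X)=0$.

Theorem 4.2 applies over every extension of $F$. So (G), with $Y=Q$ and $Y=\mathbb P$, gives $H^{*,w}(D_q\otimes\tilde{\mathcal X})=0$. The two vanishings together give $H^{*,w}(D_q)=0$. ∎

*Proof of Theorem D.* Since $2p<\dim Q$, we have $\mathrm{CH}^p(Q)=\mathbb Zh^p\oplus T$, where $T$ is the kernel of restriction to a splitting field. By transfer, a power of $2$ kills $T$. Theorem 5.2 gives $\mathrm{CH}^p(Q)/2=\mathbb F_2h^p$. So $T=2T$, and $T=0$. ∎

## 6. Two lemmas on Čech cohomology

Put $M_e=\bigoplus_wM^{w+e,w}$. Then $M_e=0$ for $e\le0$, and $Q_i$ raises $e$ by $2^i$. If $Q_0$ is acyclic, it is therefore injective on $M_1$.

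**Lemma 6.1.** *Let $X$ be a connected $\nu_{\le m}$-variety, $m\ge1$, with $H^{m+1}(F(X)/F)\ne0$. Then $Q_0:M_1\to M_2$ is bijective.*

*Proof.* Put $b=\dim X=2^m-1$. Choose $0\ne\alpha\in M^{m+1,m}$ and put $\mu=Q_{m-1}\cdots Q_0\alpha\in M^{2b+1,b}$. By Theorem 4.2, Lemma 4.1 and Lemma 3.1(b),
$$0\neq Q_0\alpha=\kappa_1\cdots\kappa_m(\mu^2).$$

Use (4.1) with $Y=X$ and $Z=\mathcal X_+$, noting that $X\times\mathcal X\simeq X$. Since $H^{2b+1,b}(X)=0$, we have $t\wedge\mu=\theta\wedge c$ for some $c\in H^{0,0}(\mathcal X)=\mathbb F_2$. So $\kappa_m(\mu z)=cz$ for $z\in H^{a,w}(\mathcal X)$ with $a>w$. Taking $z=\mu$ shows that $c=1$. In particular, multiplication by $\mu$ is injective on these groups.

Next let $z\in H^{a,w}(\mathcal X)$ with $a-w>b$. Then $z$ vanishes on $X$, so $t\wedge z=\theta\wedge z'$ for some $z'$. Hence
$$\theta\wedge z=t\wedge\mu z=\theta\wedge\mu z'.$$
As $H^{a+2b,w+b}(X)=0$, sequence (4.1) gives $z=\mu z'$.

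Now let $y\in M_2$ and put $y_i=Q_{i-1}\cdots Q_0y\in M_{2^i+1}$. We have just shown that $y_m=\mu z'$ with $z'\in M_1$. Then $0=Q_0y_m=\mu Q_0z'$. So $Q_0z'=0$, whence $z'=0$ and $y_m=0$.

Suppose $y_{i+1}=0$ for some $1\le i<m$. Then $y_i=Q_ix$ with $x\in M_1$, and $Q_iQ_0x=Q_0y_i=0$. So $Q_0x\in Q_iM_{2-2^i}=0$. Hence $x=0$ and $y_i=0$. By descending induction $Q_0y=0$, and therefore $y\in Q_0M_1$. ∎

The next lemma is essentially due to Izhboldin and Vishik [IV]. We include the argument to cover all characteristics $\neq 2$.

**Lemma 6.2.** *Let $X$ be connected and $m$-pointed, $m\ge1$, and put $b=2^m-1$. Let $N$ be an indecomposable summand of the motive of $X$. Suppose there are morphisms $\mathbf 1\{b\}\to N\to\mathbf 1$ which form a split exact sequence over every field over which $X$ has a point. Then there is $0\ne\alpha\in H^{m+1}(F(X)/F)$ such that $N_E$ is decomposable whenever $\alpha_E=0$.*

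*Proof.* By (G), the total cone of $\mathbf 1\{b\}\to N\to\mathbf 1$ has no cohomology after tensoring with $\mathcal X$. Also $N\otimes\mathcal X=N$. So there is an exact sequence
$$\cdots\to H^{a-2b-1,w-b}(\mathcal X)\to H^{a,w}(\mathcal X)\to H^{a,w}(N)\to H^{a-2b,w-b}(\mathcal X)\to\cdots.$$
Let $\mu\in M^{2b+1,b}$ be the image of $1$. It vanishes over $E$ exactly when $\mathbf 1\{b\}\to N_E$ splits. In particular $\mu\ne0$.

Since $H^{a,w}(N)=0$ for $a>2w$, the sequence gives $H^{2j+1,j}(\mathcal X)=0$ for $j<b$. It then gives $H^{2(b+j)+2,b+j}(\mathcal X)=0$ for $j<b$. Thus $Q_i\mu=0$ for $i<m$.

By (4.2), a class $y$ killed by $Q_0,\dots,Q_i$, with $i\geq1$, equals $Q_i\kappa_iy$, and $\kappa_iy$ is killed by $Q_0,\dots,Q_{i-1}$. Iterating, and using acyclicity of $Q_0$ at the end, we get $\mu=Q_{m-1}\cdots Q_0\alpha$ with $\alpha\in M^{m+1,m}$. This $\alpha$ has the required properties. ∎

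## 7. Forms split by a norm variety

### Towers

For $m\geq1$, an *$m$-tower* is a finite tower of function fields of forms of dimension $>2^m$. Such towers are used in [OVV]. If $K/F$ is an $m$-tower and $E/F$ is any extension, then the free compositum $EK$ is an $m$-tower over $E$.

An $m$-tower is injective on $H^i$ for $i\le m$, and hence on $W/I^{m+1}$. By (Q2), it preserves anisotropy of forms of dimension $\le2^m$.

Every $\varphi\in W(F)$ has anisotropic dimension $\le2^m$ over some $m$-tower, for example an initial segment of its generic splitting tower. Consequently any given element of $I^{m+1}$ dies over some $m$-tower, and any given element of $H^m$ becomes a symbol over some $m$-tower.

Let $d_m(\varphi)$ be the anisotropic dimension of $\varphi$ over any $m$-tower for which this dimension is $\le2^m$. Passing to composita shows that:

- $d_m(\varphi)$ is well defined;
- it depends only on $\varphi$ modulo $I^{m+1}(F)$;
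- it is unchanged by $m$-towers, and does not increase under any field extension.

For the rest of this section, $n\ge2$ and $X$ is a geometrically connected $\nu_{\le n-1}$-variety.

**Lemma 7.1.** *Assume $H^n(F(X)/F)\ne0$. Let $s\geq 2$, and let $\varphi\in W(F)$ satisfy $\varphi_{F(X)}\in I^s(F(X))$. Then there is $\gamma\in I^s(F)$ with $(\varphi-\gamma)_{F(X)}\in I^{s+1}(F(X))$.*

*Proof.* The class $e_s(\varphi_{F(X)})$ is unramified and its two pullbacks to $X\times X$ agree. By (2.1), we must show that its image in $M^{s+1,s-1}$ is zero. By Lemma 6.1, this image is $Q_0\omega$ for some $\omega\in H^s(F(X)/F)$.

Over every extension $E$, the operation $Q_0$ is injective on $M_1$. So $\omega_E=0$ whenever $e_s(\varphi_{E(X)})$ comes from $H^s(E)$. This happens if $\varphi_E\in I^s(E)$. By Arason–Pfister, it also happens if $\dim(\varphi_E)_{\rm an}<2^s$.

Suppose $\omega\ne0$. Choose an $s$-tower $E$ over which $\omega_E=e_s(\pi)$ for a Pfister form $\pi$, and $\psi=(\varphi_E)_{\rm an}$ has dimension $\le2^s$. Since $\omega_E\ne0$, the form $\pi$ is anisotropic and $\dim\psi=2^s$.

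Over $E(\psi)$ the anisotropic dimension drops, so $\omega$ dies and $\pi$ becomes hyperbolic. By Cassels–Pfister, $\psi$ is similar to $\pi$. Then $\varphi_E\in I^s(E)$, which forces $\omega_E=0$. This is a contradiction. ∎

When $X$ is a quadric, the next lemma follows from Scully's theorem on Witt kernels [Sc, §3]. Our proof uses the Hilbert square, as in Rost's approach to the degree formula.

**Lemma 7.2.** *Let $\varphi$ be an anisotropic form which is hyperbolic over $F(X)$. Let $E/F$ be an extension with $\dim(\varphi_E)_{\rm an}\ge2^n$. Then $2^n$ divides the Witt index of $\varphi_E$.*

*Proof.* Put $b=\dim X=2^{n-1}-1$. Let $V$ be the space of $\varphi$, of dimension $2k$. By Springer's theorem, all closed points of $X$ have even degree.

There is a rational map from $X$ to the variety of Lagrangians in $V$. Resolve its graph, using Gabber's alteration of odd degree in positive characteristic (see [HKØ]). We get a smooth projective $Y$ of dimension $b$ and a Lagrangian subbundle $S\subset V\otimes\mathcal O_Y$. By (N1) and (N2), $\eta(Y)$ is odd.

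Let $B$ be the blow-up of the diagonal in $Y\times Y$. Let $p:B\to Y$ be the first projection, and let $f:B\to Y^{[2]}=B/\Sigma_2$ be the flat double cover of the smooth Hilbert square. For a vector bundle $G$ on $Y$, put $G^{[2]}=f_*p^*G$. This is an exact functor.

We have $\mathcal O^{[2]}=\mathcal O\oplus L$, where $f^*L$ is the ideal of the exceptional divisor $\mathbb P(T_Y)$. So $\xi=c_1(L)$ satisfies $\deg\xi^{2b}=\pm\eta(Y)$, which is odd.

The surjection $V\otimes\mathcal O\cong V^\vee\otimes\mathcal O\to S^\vee$ induces a map
$$V\otimes\mathcal O_{Y^{[2]}}\to(S^\vee)^{[2]}$$
of bundles of rank $2k$. A vector in its kernel at a point lies in $S^\perp=S$ on the fiber of $f$, so it is isotropic. By Springer's theorem, the closed set where the map is not invertible has only points of even degree. The Chern classes of positive degree are supported on this set. Hence
$$\deg\big(c_i((S^\vee)^{[2]})\cdot z\big)\equiv0\pmod2\qquad\text{for all } i\ge1,\ z\in \mathrm{CH}^{2b-i}(Y^{[2]}).\tag{7.1}$$

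Let $j$ be the Witt index of $\varphi_E$; we may assume $j>0$. By hypothesis $k-j>b$, and in particular $E$ is infinite. Let $G_j$ be the Grassmannian of totally isotropic $j$-dimensional subspaces $U\subset V_E$. It is rational, so its $E$-points are dense.

Consider the pairs consisting of a point of $\mathbb P(S)$ and a subspace $U$ containing the corresponding line. They form a variety of dimension
$$(b+k-1)+\big(\dim G_j+(j-1)-(2k-2)\big)=\dim G_j+b+j-k<\dim G_j.$$
So some $U\in G_j(E)$ meets every geometric fiber of $S$ trivially. This gives an exact sequence
$$0\to S'\to S_E\to U^\vee\otimes\mathcal O\to0,$$
where $S'$ is a Lagrangian subbundle for the anisotropic form on $U^\perp/U$. Therefore
$$c\big((S^\vee)^{[2]}\big)_E=c\big((S'^\vee)^{[2]}\big)\,(1+\xi)^j .$$

Multiply the component of degree $i$ by $\xi^{2b-i}$. Apply (7.1) to $S$ over $F$ and to $S'$ over $E$. We find that $\binom ji$ is even for $1\le i\le2b$. Since $2b\ge2^{n-1}$, Lucas's theorem gives $2^n\mid j$. ∎

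## 8. Proof of Theorem A

Let $0\ne\alpha\in H^n(F(X)/F)$. The field of constants of $X$ has odd degree over $F$, since $\eta(X)$ is odd. A class which becomes a symbol over an odd degree extension is a symbol [Ro]. So we may assume that $X$ is geometrically connected. All the data, and the vanishing of $\alpha$ over $F(X)$, descend to a finitely generated subfield. So we may also assume that $F$ is finitely generated over its prime field.

For $r\ge n$, call $\varphi\in I^n(F)$ *$r$-good* if $e_n(\varphi)=\alpha$ and $d_r(\varphi)\le2^n$. In that case $d_r(\varphi)=2^n$, because $\alpha$ survives in $r$-towers. Every lift of $\alpha$ is $n$-good.

It suffices to find one $\varphi$ which is $r$-good for all large $r$. Then $\dim\varphi_{\rm an}=2^n$, so $\varphi_{\rm an}$ is similar to a Pfister form and $\alpha$ is a symbol.

**Step 1.** *If $\varphi$ is $r$-good, then $\varphi_{F(X)}\in I^{r+1}(F(X))$.*

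Choose an $r$-tower $K$ over which $\varphi$ has anisotropic dimension $2^n$. Over $K(X)$ this form lies in $I^{n+1}$, so it is hyperbolic. Now use that $K(X)/F(X)$ is an $r$-tower, and so is injective on $W/I^{r+1}$.

**Step 2.** *Let $s>n$. Suppose that $\varphi$ is $(s-1)$-good but not $s$-good, and that $\varphi_{F(X)}\in I^{s+1}(F(X))$. Then there is $0\ne\beta\in H^s(F)$ such that:*

*(a) $\varphi-\gamma$ is $s$-good for every $\gamma\in I^s(F)$ with $e_s(\gamma)=\beta$;*

*(b) $\beta_E=0$ whenever $\dim(\varphi_E)_{\rm an}\le2^n$.*

Take $\varphi$ anisotropic. Let $F_i$ be its generic splitting tower and $\varphi_i=(\varphi_{F_i})_{\rm an}$. Let $\varphi_j$ be the first of these forms of dimension $\le2^s$, and $\varphi_l$ the last of dimension $>2^n$. The assumptions on goodness give
$$j\le l,\qquad\dim\varphi_l>2^{s-1},\qquad\dim\varphi_{l+1}=2^n.$$

By Arason–Pfister, $\varphi_j$ is hyperbolic over $F_j(X)$. Lemma 7.2, applied over $F_j$, gives
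$$\dim\varphi_j\equiv\dim\varphi_l\equiv2^n\pmod{2^{n+1}}.$$
By (Q2), $(\dim\varphi_l-2^n)/2\le\dim\varphi_l-2^{s-1}$, that is, $\dim\varphi_l\ge2^s-2^n$. The congruence now forces
$$j=l,\qquad\dim\varphi_j=2^s-2^n,\qquad s\ge n+2 .$$

The form $\varphi_{j+1}$ is similar to a Pfister form. So $\varphi_j$ has exactly two higher Witt indices, and $i_1=2^{s-1}-2^n>i_2=2^{n-1}$. By (Q3), its upper motive is binary of dimension $2^{s-1}-1$. Lemma 6.2 provides
$$0\ne\beta_j\in H^s(F_j(\varphi_j)/F_j).$$

Choose an $s$-tower $K/F_j$ with $(\beta_j)_K=e_s(\pi)$ for a Pfister form $\pi$. Both $\pi$ and $(\varphi_j)_K$ are anisotropic, and $\pi$ is hyperbolic over $K(\varphi_j)$. By Cassels–Pfister,
$$(\varphi_j)_K\perp\psi\cong c\pi,\qquad c\in K^\times,\quad\dim\psi=2^n.\tag{8.1}$$

We now descend $\beta_j$ to $F$. Let $Y$ be the Grassmannian of totally isotropic subspaces of $\varphi$ of dimension $(\dim\varphi-2^n)/2$. It is geometrically integral, and it is rational over any field over which it has a point. For $E/F$, put $R(E)=H^s(E(Y)/E)$.

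We claim that for each $i\le j$ there is $\beta_i\in H^s(F_i)$ such that
$$R(E)=\{0,(\beta_i)_E\}\qquad\text{for every extension }E/F_i.\tag{8.2}$$

Let $i=j$. Then $Y_E$ is stably birational to the quadric of $(\varphi_j)_E$, so $(\beta_j)_E\in R(E)$. By (8.1) and (Q1), $R(EK)=\{0,(\beta_j)_{EK}\}$. Since $H^s(E)$ injects into $H^s(EK)$, (8.2) follows.

Let $i<j$ and suppose that $\beta_{i+1}$ is given. Then $F_{i+1}=F_i(P)$, where $P$ is the quadric of a form of dimension $>2^s$. By (8.2), each of the two pullbacks of $\beta_{i+1}$ generates the group $R(F_i(P\times P))$ of order $\leq 2$. So they agree. By Corollary 5.1, $\beta_{i+1}$ descends to some $\beta_i\in H^s(F_i)$. For $E/F_i$, the maps $H^s(E)\to H^s(E(P))$ and $H^s(E(Y))\to H^s(E(Y\times P))$ are injective. Hence (8.2) for $E$ follows from (8.2) for $E(P)$. This proves the claim.

Put $\beta=\beta_0$. It is nonzero because it restricts to $\beta_j$. In the situation of (b), $Y_E$ is rational, so $R(E)=0$ and $\beta_E=0$. For (a), equation (8.1) gives $(\varphi-\gamma)_K\equiv-\psi\pmod{I^{s+1}(K)}$. Since $K/F$ is an $s$-tower, $d_s(\varphi-\gamma)\le2^n$.

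**Step 3.** *There is an $r$-good form for every $r\ge n$.*

Suppose $\varphi$ is $(s-1)$-good. By Step 1 and Lemma 7.1, we can change $\varphi$ by an element of $I^s(F)$ so that $\varphi_{F(X)}\in I^{s+1}(F(X))$. The new form is still $(s-1)$-good. Either it is $s$-good, or Step 2(a) gives an $s$-good form.

**Step 4.** *Termination.*

The fields $F(\sqrt{-1})$ and $F(X)(\sqrt{-1})$ have finite $2$-cohomological dimension. So there is $r\ge n$ such that, for $L\in\{F,F(X)\}$ and all $s>r$, the total signature is an isomorphism
$$I^s(L)\xrightarrow{\ \sim\ }C(\mathrm{Ord}(L),2^s\mathbb Z).\tag{8.3}$$
This is due to Elman and Lam; see [EKM, §35]. The target is the group of continuous functions on the space of orderings, and is zero if $L$ is nonreal. In particular, for $s>r$, a class in $H^s(F)$ which vanishes over all real closures of $F$ is zero.

Take an $r$-good $\varphi$. Write its signature as $\sigma+2^{r+1}\sigma'$, where $\sigma,\sigma'$ are continuous integer-valued functions and $-2^r<\sigma\le2^r$. At an ordering $o$, with real closure $F_o$, we have
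$$|\sigma(o)|=d_r(\varphi_{F_o})\le2^n.$$
By (8.3), we may subtract from $\varphi$ an element of $I^{r+1}(F)$ with signature $2^{r+1}\sigma'$. Then $\varphi$ is still $r$-good, and all its signatures have absolute value $\le2^n$.

By Step 1, $\varphi_{F(X)}\in I^{r+1}(F(X))$. Its signatures are divisible by $2^{r+1}$ and bounded by $2^n$, so they vanish. By (8.3), $\varphi_{F(X)}=0$.

Suppose that $\varphi$ is $(s-1)$-good but not $s$-good for some $s>r$. Step 2 gives $0\ne\beta\in H^s(F)$. By (b), $\beta$ vanishes over every real closure of $F$, so $\beta=0$. This is a contradiction. Hence $\varphi$ is $s$-good for all $s\ge r$, and Theorem A is proved. ∎

## 9. Proof of Corollary B

**1.** The implication (i)⇒(iii) is Rost's decomposition of the motive of a Pfister neighbor (see [Vi]).

Assume (iii). By (Q2) and (Q3), the upper motive has dimension $2^{n-1}-1$. Lemma 6.2 then gives (ii).

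Assume (ii), and take $0\ne\alpha\in H^n(F(q)/F)$. The class $\alpha$ dies over every field over which $q$ is isotropic. So it is split by a subquadric of dimension $2^{n-1}-1$. By Theorem A, $\alpha=e_n(\pi)$ for an anisotropic Pfister form $\pi$. This form is hyperbolic over $F(q)$, so $q$ is similar to a subform of $\pi$. This is (i).

**2.** The first assertion follows from (Q3). For the second, the anisotropic part of $q_{F(q)}$ has dimension $2^n-\dim q<3\cdot2^{n-3}$. By (Q2), all its higher Witt indices are at most $2^{n-3}<i_1(q)$.

**3.** We may assume that $q$ is anisotropic. Twist the summand so that it becomes a motive $U$ with $U_{\bar F}=\mathbf 1\oplus\mathbf 1\{b\}$, $b>0$. We use the standard description of summands of quadrics ([Vi, §4], [K2]):

- $U$ is the upper motive of an orthogonal Grassmannian $Y$ of $q$, and it splits whenever $Y$ has a point;
- the inclusion $\mathbf 1\{b\}\to U$ is defined over $F$;
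- over some field $F_j$ of the generic splitting tower, $U$ is the upper motive of the quadric of $(q_{F_j})_{\rm an}$.

By part 1, $(q_{F_j})_{\rm an}$ is a Pfister neighbor. So $b=2^{n-1}-1$ for some $n\geq2$, and $U_{F_j}$ is the upper motive of an anisotropic quadric $P$ of dimension $b$.

The composite $\mathbf 1\{b\}\to U\to Y$ is a cycle of dimension $b$ on $Y$. Choose a prime component with nonzero projection to $U_{\bar F}$, and let $W\to Y$ be a resolution of it. Over $F_j$, the composite $W\to Y\to U\to P$ is a correspondence with both multiplicities odd. Neither $W_{F_j}$ nor $P$ has a point of odd degree.

Applying (N1) to resolutions of the components of this correspondence gives $\eta(W)\equiv\eta(P)\equiv1\pmod2$. By (N2), $W$ is a $\nu_{n-1}$-variety. In characteristic $0$ it is therefore a $\nu_{\le n-1}$-variety, and $Y$ is $(n-1)$-pointed.

Lemma 6.2 gives $0\ne\alpha\in H^n(F(Y)/F)$. It dies over $F(W)$, so $\alpha=e_n(\pi)$ for a Pfister form $\pi$ by Theorem A. The form $\pi$ is isotropic over $F(Y)$. Conversely, $U$ splits over $F(\pi)$ by Lemma 6.2, so $Y$ has a zero-cycle of odd degree over $F(\pi)$. Hence $Y$ and the Pfister quadric have isomorphic upper motives [K2, §2]. That is, $U$ is the Rost motive of $\alpha$.

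**4.** By its construction in [Se], the invariant is either zero or split by a $\nu_4$-variety. Apply Theorem A. ∎

## References

[BJ] P. Brosnan, R. Joshua, *Comparison of motivic and simplicial operations in mod-$l$ motivic and étale cohomology*, Contemp. Math. 648 (2015).

[EKM] R. Elman, N. Karpenko, A. Merkurjev, *The algebraic and geometric theory of quadratic forms*, AMS, 2008.

[GW] B. Guillou, C. Weibel, *Operations in étale and motivic cohomology*, Trans. AMS 372 (2019).

[HKØ] M. Hoyois, S. Kelly, P. A. Østvær, *The motivic Steenrod algebra in positive characteristic*, JEMS 19 (2017).

[Ho] D. Hoffmann, *Isotropy of quadratic forms over the function field of a quadric*, Math. Z. 220 (1995).

[IV] O. Izhboldin, A. Vishik, *Quadratic forms with absolutely maximal splitting*, Contemp. Math. 272 (2000).

[K1] N. Karpenko, *Chow groups of quadrics and the stabilization conjecture*, Adv. Soviet Math. 4 (1991).

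[K2] N. Karpenko, *Upper motives of algebraic groups and incompressibility of Severi–Brauer varieties*, J. reine angew. Math. 677 (2013); see also *Upper motives of outer algebraic groups*, Dev. Math. 18 (2010).

[KRS] B. Kahn, M. Rost, R. Sujatha, *Unramified cohomology of quadrics, I*, Amer. J. Math. 120 (1998).

[LS] A. Lavrenov, P. Sechin, *Invertible Morava motives in quadrics*, arXiv:2504.20029.

[M1] A. Merkurjev, *Algebraic oriented cohomology theories*, Contemp. Math. 300 (2002).

[M2] A. Merkurjev, *Steenrod operations and degree formulas*, J. reine angew. Math. 565 (2003).

[MVW] C. Mazza, V. Voevodsky, C. Weibel, *Lecture notes on motivic cohomology*, AMS, 2006.

[OVV] D. Orlov, A. Vishik, V. Voevodsky, *An exact sequence for $K^M_*/2$ with applications to quadratic forms*, Ann. of Math. 165 (2007).

[PS] V. Petrov, N. Semenov, *Morava K-theory of twisted flag varieties*, arXiv preprint, 2014.

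[Ro] M. Rost, *A descent property for Pfister forms*, J. Ramanujan Math. Soc. 14 (1999).

[Sc] S. Scully, *Hyperbolicity and near hyperbolicity of quadratic forms over function fields of quadrics*, arXiv:1609.07100.

[Se] N. Semenov, *Motivic construction of cohomological invariants*, Comment. Math. Helv. 91 (2016).

[SS] P. Sechin, N. Semenov, *Applications of the Morava K-theory to algebraic groups*, Ann. Sci. ÉNS 54 (2021).

[Vi] A. Vishik, *Motives of quadrics with applications to the theory of quadratic forms*, Lecture Notes in Math. 1835 (2004).

[V1] V. Voevodsky, *Reduced power operations in motivic cohomology*, Publ. Math. IHÉS 98 (2003).

[V2] V. Voevodsky, *Motivic cohomology with $\mathbb Z/2$-coefficients*, Publ. Math. IHÉS 98 (2003).

[V3] V. Voevodsky, *Motivic Eilenberg–MacLane spaces*, Publ. Math. IHÉS 112 (2010).
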